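\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\title[Contractive determinantal representations]{Contractive determinantal representations of stable polynomials: optimal size and boundary zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{15A15, 32A08, 47A48, 14P10, 14E15}
\keywords{Contractive determinantal representation; stable polynomial; Cartan domain; hyperbolic polynomial; resolution of singularities.}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
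\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\begin{abstract}
We prove that a polynomial $p$ of degree $D$, with $p(0)=1$ and with no zeros on the closed unit ball of an arbitrary norm on $\C^d$, has a strictly contractive determinantal representation. For $d\ge2$ and a fixed zero-free neighborhood of the ball, its size is $O(D^{d/2})$, which is optimal. On the polydisk we also allow boundary zeros: if all zeros of $p$ in the closed polydisk lie on the torus, then $p$ divides $\det(I-KZ_n)$ for some contraction $K$. For $d\ge4$ an extra factor is unavoidable. It follows that every hyperbolic polynomial divides the determinant of a Hermitian pencil which is positive definite on a prescribed compact subset of the open hyperbolicity cone.
\end{abstract}

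\maketitle

\section{Introduction}\label{sec:intro}

A polynomial $p\in\C[z_1,\ldots,z_d]$ is stable on a domain if it does not vanish there, and strongly stable if it does not vanish on the closure. On the unit polydisk $\D^d$, stability is evident from an identity
\begin{equation}\label{eq:polydisk}
p=\det(I-KZ_n),\qquad Z_n=\diag[z_1I_{n_1},\ldots,z_dI_{n_d}],\qquad \|K\|\le1.
\end{equation}
For $d\le2$, every stable $p$ with $p(0)=1$ satisfies such an identity with $n$ equal to its multi-degree \cite{Kummert,GKVVW2}. For $d>2$, larger matrices are needed in general; see \cite{GKVW,GKVVW}.

More generally, let $\bP=\bigoplus_{r=1}^k\bP^{(r)}$ be a matrix polynomial. On the domain $\{z\colon\|\bP(z)\|<1\}$, the corresponding certificate of strong stability is
\begin{equation}\label{eq:P}
p=\det(I-K\bP_n),\qquad \bP_n=\bigoplus_{r=1}^k(\bP^{(r)}\otimes I_{n_r}),\qquad\|K\|<1.
\end{equation}
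Grinshpan, Kaliuzhnyi-Verbovetskyi, Vinnikov, and Woerdeman \cite{GKVVW1} showed, under an Archimedean condition on $\bP$, that every strongly stable polynomial is a factor of such a determinant; see \cite{VW} for tube domains. The main theorem of \cite{GKVVW} removes the extra factor for irreducible polynomials on a matrix polyball, where the entries of the $\bP^{(r)}$ are independent variables. It gives no bound on $n$ and does not allow boundary zeros.\footnote{Its proof uses a version of a theorem on singularities of noncommutative rational functions that was later amended by Vol\v{c}i\v{c} \cite{Volcic}. Poles can be lost on passing to commuting variables, as $(z_1z_2-z_2z_1)(1-z_1)^{-1}$ shows. We use none of the results of \cite{GKVVW}, so Theorem \ref{thm:ball} also gives an independent proof of its main theorem.}

In this paper, we first extend that theorem to the unit ball $\Omega$ of any norm, and determine the order of the size (Theorem \ref{thm:ball}). In particular, \eqref{eq:P} holds with no extra factor for every injective linear $\bP$, hence on all products of classical Cartan domains. If $p$ has degree $D$ and no zeros in $\rho\Omega$, $\rho>1$, then size $C(\Omega,\rho)D^{d/2}$ suffices for $d\ge2$. This order is needed even with no constraint on the norm of $K$. For nonlinear $\bP$ with $\bP(0)=0$, we characterize the polynomials of the form \eqref{eq:P} (Corollary \ref{cor:P}).

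One would like to replace strong stability by stability. For exact representations this fails on $\D^d$, $d\ge4$. On a polyball other than a polydisk it fails even if an extra factor is allowed, by an observation of Knese, Pascoe, and Sola \cite{KPS}; see Proposition \ref{prop:sharp}. This leaves the question whether every $\D^d$-stable polynomial divides a determinant as in \eqref{eq:polydisk}. We prove that it does whenever its boundary zeros lie on the torus $\T^d$, however many and however singular they are (Theorem \ref{thm:torus}). By Hurwitz's theorem, the stable polynomials left out are those which vanish on a whole coordinate disk in the boundary. For them the question remains open when $d\ge3$. We also do not know whether the extra factor is needed when $d=3$.

Theorem \ref{thm:torus} has a consequence for hyperbolic polynomials. Kummer \cite{Kummer} proved that a strictly hyperbolic polynomial divides the determinant of a definite pencil, and Kummer and Netzer \cite{KN} showed that its hyperbolicity cone is spectrahedral. Without strictness the latter statement, the generalized Lax conjecture, is false \cite{OpenAI}. We show that the former holds for all hyperbolic polynomials, with a pencil that is positive definite on any given compact subset of the open cone (Corollary \ref{cor:hyp}).

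The proofs have two independent components. Section \ref{sec:real} writes a strongly stable polynomial as a product of factors close to $1$ plus a tiny remainder, and realizes each piece by a weighted graph. The splitting of monomials used there, and the order $D^{d/2}$ for unconstrained representations, are due to Boralevi, van Doornmalen, Draisma, Hochstenbach, and Plestenjak \cite{BDDHP}. Section \ref{sec:order} works with Hermitian kernels on the zero set of $p$, as do \cite{KN} and the lurking contraction argument of \cite{GKVVW1}. If no certificate exists, these kernels can be ordered, and the ordering yields a valuation, as in the theory of semiorderings \cite{PD}. We follow this valuation through a resolution of singularities. Blow-ups were applied to roots of hyperbolic polynomials in \cite{KP} and to quotients of squared norms in \cite{Varolin}; our treatment of the differences $f\otimes1-1\otimes\bar f$ is modeled on the theory of Arf rings \cite{Lipman}. The main theorems and their corollaries are in Section \ref{sec:main}.

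\section{Realizations and factorizations of polynomials on the unit ball of a norm}\label{sec:real}

Let $\Omega$ be the open unit ball of a norm on $\C^d$, and put $\kappa=\max\{1,d/2\}$. We call a linear form contractive if its modulus is at most $1$ on $\Omega$. A \emph{diagonal pencil} is a diagonal matrix $\Lambda$ whose entries are contractive linear forms. We write $|A|$ for the matrix of moduli of the entries of $A$. For a power series $f$ with homogeneous parts $f_k$, let
$$\|f\|_r=\sum_{k\ge0}r^k\sup_\Omega|f_k|.$$
This norm is submultiplicative and dominates $|f|$ on $r\overline\Omega$.

\begin{lem}\label{lem:real}
For $r>1$ there is $C_0=C_0(\Omega,r)$ such that every polynomial $f$ of degree $D$ with $f(0)=0$ can be written as
$$f=c\Lambda(I-A\Lambda)^{-1}b,\qquad |c|(I-|A|)^{-1}|b|\le C_0\|f\|_r,$$
where $\Lambda$ is a diagonal pencil of size at most $C_0D^\kappa$, the matrix $A$ is strictly upper triangular, $c$ is a row, and $b$ is a column.
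\end{lem}

\begin{proof}
Fix $s\in(1,r)$ and a smoothly bounded convex domain $G$ with $s\Omega\subset G\subset r\Omega$. For $\zeta\in\partial G$, let $w_\zeta$ be the linear form such that $\{w_\zeta=1\}$ is the complex tangent hyperplane at $\zeta$. This hyperplane misses $s\Omega$, so $|w_\zeta|\le1/s$ on $\Omega$. By the Cauchy--Leray formula \cite[Chapter IV]{Range}, there is a finite complex measure $\mu$, independent of $f$, such that
$$f(z)=\int_{\partial G}\frac{f(\zeta)\,d\mu(\zeta)}{(1-w_\zeta(z))^d},\qquad z\in G.$$
Every form $w$ of norm at most $1/s$ lies in an open set
$$\Big\{\sum_j\alpha_jx_j\colon\sum_j|\alpha_j|<s^{-1/2}\Big\}$$
for some basis $x_1,\ldots,x_d$ of contractive forms: take $x_1$ to be of norm $1$, with $w$ a multiple of it. By compactness, finitely many bases suffice. Partition $\partial G$ accordingly, expand the kernel, and discard the terms of degree $0$ or greater than $D$, whose total is zero. This writes $f$ as a sum of a fixed number of polynomials, each in one of the bases, and the moduli of their coefficients add up to $O(\|f\|_r)$. Realizations can be added by taking direct sums. So it suffices to realize $f=\sum f_\alpha x^\alpha$ with size $O(D^\kappa)$ and with $|c|(I-|A|)^{-1}|b|=\sum|f_\alpha|$.

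We choose sets $S$ and $T$ of monomials as follows. Let $e=\lfloor d/2\rfloor$. Let $S_0$ and $T_0$ consist of the monomials of degree at most $D$ in $x_1,\ldots,x_e$ and in $x_{e+1},\ldots,x_{2e}$, respectively. For even $d$, put $S=S_0$ and $T=T_0$. For odd $d$, put $h=\lceil\sqrt D\rceil$ and
$$S=\{ux_d^a\colon u\in S_0,\ 0\le a<h\},\qquad T=\{vx_d^{ah}\colon v\in T_0,\ 0\le a\le h\}\cup\{1,x_d,\ldots,x_d^{h^2}\}.$$
Both sets have $O(D^\kappa)$ elements. Every monomial of degree at most $D$ is a product $uv$ with $u\in S$ and $v\in T$; fix one such factorization for each. Every element $u\ne1$ of either set is a variable, which we call its label, times another element $\pi(u)$ of the same set.

Form an acyclic graph on the disjoint union of $S$ and $T$. It has edges $\pi(u)\to u$ in $S$ and $v\to\pi(v)$ in $T$, of weight $1$, and an edge $u\to v$ of weight $f_\alpha$ for each chosen factorization $x^\alpha=uv$, $\alpha\neq0$. Let $\Lambda$ list the labels. Let $c$, $b$, and $A$ list the weights of the edges leaving $1\in S$, entering $1\in T$, and joining labeled vertices, respectively. Then $c\Lambda(I-A\Lambda)^{-1}b$ is a sum over the paths from $1\in S$ to $1\in T$, and the path through $u\to v$ contributes $f_\alpha x^\alpha$. Both required identities follow.
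\end{proof}

\begin{lem}\label{lem:factor}
Let $1<r<\rho$ and $0<\varepsilon\le1/4$. Every polynomial $p$ of degree $D\ge1$ with $p(0)=1$ and no zeros in $\rho\Omega$ can be written as
$$p=\prod_{i=1}^M(1-v_i)-v_0,\qquad M\ge2,$$
where the $v_i$ are polynomials vanishing at $0$, and
$$\|v_i\|_r\le\varepsilon\quad(i\ge1),\qquad\|v_0\|_r\le2^{-M}\varepsilon,\qquad\sum_{i=0}^M(\deg v_i)^\kappa=O(D^\kappa).$$
The implied constant depends only on $d,r,\rho,\varepsilon$.
\end{lem}

\begin{proof}
Fix $r_*>r$ and $\eta>0$ with $r_*e^\eta<\rho$. Put
$$r_s=r_*e^{\eta/(s+1)},\qquad k_s=\lceil2(s+1)(s+2)/\eta\rceil,$$
so that $(r_{s+1}/r_s)^{k_s}\le1/4$. For $z\in\Omega$, we have $p(tz)=\prod_{i=1}^D(1-a_it)$ with $|a_i|\le1/\rho$. Hence the part of degree $k$ of $h_0=\log p$ is bounded by $D\rho^{-k}$ on $\Omega$. We can therefore choose an integer $S\ge0$ with $\|h_0\|_{r_0}\le2^S\varepsilon$ and $2^S=O(D)$.

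Suppose that $s\le S$, $h_s(0)=0$, and $\|h_s\|_{r_s}\le2^{S-s}\varepsilon$. Let $u_s$ be the Taylor polynomial of degree $k_s$ of $2^{s-S}h_s$, so that $\|u_s\|_{r_s}\le\varepsilon$. Put $h_{s+1}=h_s-2^{S-s}\log(1+u_s)$. Then
$$2^{s-S}\|h_{s+1}\|_{r_{s+1}}\le\|2^{s-S}h_s-u_s\|_{r_{s+1}}+\|u_s-\log(1+u_s)\|_{r_{s+1}}\le\frac\varepsilon4+\varepsilon^2\le\frac\varepsilon2,$$
and the induction continues. We arrive at
$$p=fe^h,\qquad f=\prod_{s=0}^S(1+u_s)^{2^{S-s}},\qquad\|h\|_{r_*}\le\varepsilon/2.$$
Put $M=2^{S+1}$, and denote the $M-1$ factors of $f$ by $1-v_1,\ldots,1-v_{M-1}$. The sum of their degrees, and the sum of the $\kappa$-th powers of their degrees, are at most $\sum_s2^{S-s}k_s^\kappa=O(D)$.

Finally, let $1-v_M$ be the Taylor polynomial of $e^h$ of degree $k$, and let $v_0=f(1-v_M)-p$. Since $\|e^h-1\|_{r_*}\le\varepsilon$, we have $\|v_M\|_r\le\varepsilon$ and $\|v_0\|_r\le2^M\varepsilon(r/r_*)^k$. A suitable $k=O(M)$ gives $\|v_0\|_r\le2^{-M}\varepsilon$. Both $v_M$ and $v_0$ then have degree $O(D)$.
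\end{proof}

\section{Orderings of Hermitian kernels and singularities of stable hypersurfaces}\label{sec:order}

Let $p$ be an irreducible polynomial with $p(0)=1$, let $F$ be the fraction field of $\C[z]/(p)$, and let $\overline F$ be the complex conjugate field. The algebra of kernels $\cA=F\otimes_\C\overline F$ is an integral domain, because $\C$ is algebraically closed. For $f\in F$, we write $f$ for $f\otimes1$ and $\bar f$ for $1\otimes\bar f$. Elements of $\cA$ fixed by the involution $f\bar g\mapsto g\bar f$ are called Hermitian. Put $|f|^2=f\bar f$ and $\Delta f=(f-\bar f)/2i$. Then
\begin{equation}\label{eq:leibniz}
\Delta(fg)=f\Delta g+\bar g\Delta f,\qquad\Delta(1/f)=-\Delta f/|f|^2.
\end{equation}

A \emph{local state} consists of the following data.
\begin{itemize}
\item A valuation ring $\cO$ of $F$ containing $\C$, with residue field $\C$ and residue map $\chi$. We extend $\chi$ to $\cR=\cO\otimes_\C\overline\cO$ by $\chi(f\bar g)=\chi(f)\overline{\chi(g)}$.
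\item An $\cR$-submodule $\cM\subset\cA$ and a linear functional $L\colon\cM\to\C$ such that $L(\beta h)=\chi(\beta)L(h)$ for $\beta\in\cR$, $h\in\cM$, and $L(|f|^2)\ge0$ whenever $f\in F$ and $|f|^2\in\cM$.
\end{itemize}
Note that $\ker L$ is also an $\cR$-module.

\begin{lem}\label{lem:state}
Suppose that $p$ divides no polynomial $\det(I-KZ_n)$ with $\|K\|\le1$. Then there is a local state with the following property. Write $z_j=a_j/b_j$, where $a_j,b_j\in\cO$ and one of the two equals $1$, and put $s_j=|b_j|^2-|a_j|^2$. For a suitable such choice, the $s_j$ lie in $\cM$, and the numbers $L(s_j)$ are nonnegative and not all zero.
\end{lem}

\begin{proof}
Let $\Sigma$ be the set of nonempty sums of elements $|f|^2$ with $f\ne0$. Let $\cC_0$ consist of the elements
$$\sigma_0+\sum_{j=1}^d(1-|z_j|^2)\sigma_j,\qquad\sigma_0,\ldots,\sigma_d\in\Sigma\cup\{0\}\ \text{not all zero}.$$
Applying $\phi\otimes\bar\phi$, for $\C$-linear functionals $\phi$ on $F$, shows that $0\notin\Sigma$. We claim that $0\notin\cC_0$. Otherwise there are vectors $v,w$ over $F$, not both zero, with
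$$\|\phi(v)\|^2+\|\phi(w)\|^2=\|\phi(Z_nv)\|^2\quad\text{for all }\phi.$$
Then $v\ne0$, and $\phi(Z_nv)\mapsto\phi(v)$ extends to a contraction $K$. So $v=KZ_nv$ and $\det(I-KZ_n)=0$ in $F$, contrary to the hypothesis.

By Zorn's lemma, $\cC_0$ lies in a maximal set $\cC$ of nonzero Hermitian elements that is closed under addition and under multiplication by $\Sigma$. Let $h\ne0$ be Hermitian. If $h\notin\cC$, then maximality gives $0\in\cC+h\Sigma$, so $-h\sigma\in\cC$ for some $\sigma\in\Sigma$. If also $-h\notin\cC$, then $h\sigma'\in\cC$ for some $\sigma'\in\Sigma$, and $0=-h\sigma\sigma'+h\sigma'\sigma\in\cC$, which is impossible. Thus $\cC$ is the positive cone of a total order on the Hermitian elements, and multiplication by $\Sigma$ preserves this order.

Put
$$r=\sum_j(1-|z_j|^2)\prod_{k\ne j}(1+|z_k|^2)>0,\qquad\cO=\{f\in F\colon|f|^2r\le Cr\text{ for some }C\in\R\}.$$
The parallelogram law shows that $\cO$ is a ring. Since the order is total, $\cO$ contains $f$ or $1/f$ for each $f\neq0$. Choose $a_j,b_j$ as in the statement, and put
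$$s=|b_1\cdots b_d|^2r=\sum_js_j\prod_{k\ne j}(|a_k|^2+|b_k|^2).$$
Let $\cM$ be the complex span of the Hermitian $h$ such that $-Cs\le h\le Cs$ for some $C\in\R$. For such $h$ put $L(h)=\inf\{C\colon h\le Cs\}$. This extends to a linear functional on $\cM$ which is nonnegative on $\cC\cap\cM$ and satisfies $L(s)=1$.

For $f\in\cO$ we have $|f|^2s\le Cs$ for some $C$, so multiplication by $|f|^2$ preserves $\cM$ and $\ker L$. By polarization, so does all of $\cR$. Hence $\cR$ acts on $\cM/\ker L\cong\C$ by a character $\chi$, which is real on Hermitian elements. As $\cO$ is local, $\chi|_\cO$ is its residue map. Finally, $0<s_j\le s$, and $L(s)=1$ is a linear combination of the $L(s_j)$.
\end{proof}

We will use Hironaka's theorem in the following form \cite[Main Theorem II]{Hironaka}; see also \cite[Chapter 3]{Kollar}. \emph{Given a nonzero ideal of $\R[x_1,\ldots,x_d]$, there is a finite sequence of blow-ups of affine space, along nonsingular centers defined over $\R$, such that the exceptional divisor always has simple normal crossings, the weak transform of the ideal has constant order along each center, and the last weak transform is the unit ideal.} Here the weak transform is the pull-back divided by the $k$-th power of a local equation of the new exceptional divisor, where $k$ is the order along the center.

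\begin{prop}\label{prop:local}
Given a local state, let $x_1,\ldots,x_d\in\cO$ satisfy $\chi(x_j)=0$ and $\Delta x_j\in\cM$. Suppose that $\omega=(L(\Delta x_j))_{j=1}^d$ is a nonzero real vector. Let $Q$ be a complex polynomial such that $Q(u+\lambda\omega)\ne0$ whenever $u\in\R^d$ and $\im\lambda>0$. Then $Q(x_1,\ldots,x_d)\ne0$ in $F$.
\end{prop}

\begin{proof}
Assume that $Q(x)=0$. Apply Hironaka's theorem to the ideal generated by the real and imaginary parts of $Q$. At each stage of the sequence we will construct:
\begin{itemize}
\item a real point $o$, with real local ring $R$, and an $\R$-algebra homomorphism $R\to\cO$ such that $\chi(a)=a(o)$; we denote $a\in R$ and its image by the same letter;
\item an element $Q\in R\otimes_\R\C$ that maps to $0$ in $\cO$, and whose real and imaginary parts generate the weak transform at $o$;
\item elements $m,W\in F$, and a nonzero $V\in R$ whose divisor is supported on the exceptional divisor;
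\item real-analytic coordinates $(y,t)\in\R^{d-1}\times\R$ centered at $o$.
\end{itemize}
These will have three properties.
\begin{enumerate}
\item[(a)] For all $a\in R$, we have $m\Delta a\in\cM$ and $L(m\Delta a)=\partial_ta(o)$.
\item[(b)] $m\bar V-|W|^2\in\ker L$.
\item[(c)] Near $o$, $Q$ is a unit times a Weierstrass polynomial $\prod_{i=1}^k(t-\lambda_i(y))$, and for some $C$ and all small real $(y,t)$,
$$V(y,t)\im\lambda_i(y)\le0,\qquad|\im\lambda_i(y)|\le C|V(y,t)|.$$
\end{enumerate}
Since $Q(o)=\chi(Q)=0$, such data cannot exist at the last stage. This will be the desired contradiction.

At the start, take $o=0$, $m=V=W=1$, and linear coordinates in which $\partial_t$ is the derivative along $\omega$. Then (a) follows from \eqref{eq:leibniz}, (b) is trivial, and (c) follows from the Weierstrass preparation theorem. A blow-up whose center misses $o$ changes nothing. So let the next center $Y$ contain $o$, and let $I_Y\subset R$ be its ideal.

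\emph{Step 1: the position of the center.} Replacing $t$ by $t-k^{-1}\re\sum_i\lambda_i(y)$ preserves (a)--(c), so assume that $\re\sum_i\lambda_i=0$. The function $\psi=-\im\sum_i\lambda_i$ is analytic. By (c), the numbers $\im\lambda_i(y)$ do not have opposite signs, so $\sum_i|\im\lambda_i|=|\psi|$. Therefore
$$\sum_i|\lambda_i|^2\le\re\sum_i\lambda_i^2+2\psi^2.$$
The right side is analytic, nonnegative, and zero at $y=0$, so it is $O(|y|^2)$. Thus $\lambda_i=O(|y|)$, and $Q$ has order $k$ at $o$. It then has order $k$ along $Y$, that is, $Q\in I_Y^k\otimes\C$.

At a real point $(y,t)$ of $Y$, all the $\lambda_i(y)$ must equal $t$, whence $t=0$ and $\psi(y)=0$. After a change of the coordinates $y$, we have $Y=\{t=y_1=\cdots=y_l=0\}$. The leading form $Q_k(t,y_1,\ldots,y_l)$ of $Q$ at $o$ contains the monomial $t^k$.

\emph{Step 2: the direction of the valuation.} Choose generators $a_0,\ldots,a_l$ of $I_Y$ whose differentials at $o$ are $dt,dy_1,\ldots,dy_l$. By (a), $a_0\ne0$ in $F$. One of the generators, say $g$, divides all of them in $\cO$. Put $b_j=a_j/g$ and $\eta_j=\chi(b_j)$, and let $R[b]\subset R[1/g]$ be the algebra generated by the $b_j$ over $R$. The element $Q'=Q/g^k\in R[b]\otimes\C$ maps to $0$, so $Q_k(\eta)=0$. Since $\eta\ne0$, we get $l\ge1$ and $(\eta_1,\ldots,\eta_l)\ne0$. After renumbering, we may therefore take $g=a_1$, so that $\eta_1=1$.

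Put $m'=mg$. By (a) we have $m\Delta g\in\ker L$, and by \eqref{eq:leibniz} we have $m'\Delta b_j=m\Delta a_j-\bar b_jm\Delta g$. Hence $m'\Delta a\in\cM$ for all $a\in R[b]$, and
\begin{equation}\label{eq:newder}
L(m'\Delta b_0)=1,\qquad L(m'\Delta b_j)=0\quad(j\ge1),\qquad L(m'\Delta a)=0\quad(a\in R).
\end{equation}
Computing $L(m'\Delta b_0\,\Delta b_j)$ in two ways gives $\im\eta_j=0$ for $j\ge1$.

\emph{Step 3: the new inequalities.} Define
$$(V',W')=\begin{cases}(V/g,\ W)&\text{if }V\in I_Y,\\(gV,\ gW)&\text{if }V\notin I_Y.\end{cases}$$
Then $V'\in R[b]$, and (b) holds for $m',V',W'$. Indeed, in the first case $m'\bar V'-m\bar V=2i\bar V'm\Delta g\in\ker L$, and in the second case (b) is multiplied by $|g|^2$.

Consider the real chart of the blow-up with coordinates $\tau=t/y_1$, $y_j'=y_j/y_1-\eta_j$ for $2\le j\le l$, and $y_j'=y_j$ for the other $j$. On the line $y'=0$ we have $g/y_1=1$, $b_0=\tau$, and $b_j=\eta_j$ for $j\ge1$. Near this line, $Q'$ is a unit times $\prod_i(\tau-\mu_i(y'))$, where $\mu_i=\lambda_i/y_1$. This product has analytic coefficients, and the $\mu_i(0)$ are the roots of $Q_k(\,\cdot\,,\eta_1,\ldots,\eta_l)$. We claim that near each real point of the line,
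\begin{equation}\label{eq:newineq}
V'\im\mu_i\le0,\qquad|\im\mu_i|\le C'|V'|.
\end{equation}
By continuity it suffices to check this for $y_1\ne0$. The first inequality follows at once from (c), and so does the second if $V\in I_Y$.

Let $V\notin I_Y$. By the normal crossings property, $V$ is a unit times a monomial in some real local coordinates at $o$. Since $|\psi|\le kC|V|$, the quotient $\psi/V$ is analytic. It is nonnegative by (c). It vanishes on $Y$, because $\psi$ does and $V$ does not vanish identically there. Hence
$$\psi/V=O(t^2+y_1^2+\cdots+y_l^2)=O(y_1^2).$$
Thus $|\im\mu_i|\le|\psi/y_1|=O(|y_1V|)$, which proves \eqref{eq:newineq}.

\emph{Step 4: $\eta_0$ is real.} Suppose not. Since $\eta_0$ is one of the $\mu_i(0)$, \eqref{eq:newineq} gives $V'(0,\tau)\im\eta_0<0$ for all real $\tau$. But $V'(0,\tau)$ is an affine function of $\tau$, whose value at $\tau=\eta_0$ is $\chi(V')$. So it is a real constant $v=\chi(V')$, and
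\begin{equation}\label{eq:sign}
v\im\eta_0<0.
\end{equation}
By \eqref{eq:newineq} again, $\bar\eta_0$ is not among the $\mu_i(0)$.

Write $Q'=f+ih$ with $f,h\in R[b]$. The residue of $f-ih$ is the conjugate of $Q_k(\bar\eta_0,\eta_1,\ldots,\eta_l)\ne0$, so $f-ih$ is a unit of $\cO$. On the other hand, $f+ih=0$ in $F$ gives $\bar f-i\bar h=0$ in $\cA$, and so $f-ih=2i\Delta f+2\Delta h$. It follows that $m'(f-ih)\in\cM$, and hence $m'\in\cM$. Now (b) gives $|W'|^2\in\cM$ and $vL(m')=L(|W'|^2)\ge0$, while \eqref{eq:newder} gives $L(m')\im\eta_0=1$. Together these contradict \eqref{eq:sign}.

\emph{Step 5: the new data.} The real vector $\eta$ defines a real point $o'$ of the blow-up. Its local ring $R'$ is the localization of $R[b]$ at the kernel of $\chi$, so it maps to $\cO$. Take $Q',m',V',W'$ as above, and the coordinates $(y',t')$ with $t'=\tau-\eta_0$. Property (b) was checked in Step 3, and (c) follows from \eqref{eq:newineq} by keeping the roots with $\mu_i(0)=\eta_0$. By \eqref{eq:leibniz}, the map $a\mapsto L(m'\Delta a)$ is defined on $R'$ and is a derivation at $o'$. By \eqref{eq:newder}, it agrees with $\partial_{t'}=y_1\partial_t$ at $o'$ on $R$ and on the $b_j$. This proves (a) and completes the induction.
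\end{proof}

\section{Contractive determinantal representations of stable polynomials}\label{sec:main}

Our first main theorem concerns strongly stable polynomials. Such a polynomial has no zeros in $\rho\Omega$ for some $\rho>1$.

\begin{thm}\label{thm:ball}
Let $\Omega$ be the open unit ball of a norm on $\C^d$, let $\rho>1$, and let $\kappa=\max\{1,d/2\}$. Let $p$ be a polynomial of degree $D\ge1$ with $p(0)=1$ and no zeros in $\rho\Omega$.
\begin{enumerate}
\item[(i)] There are a diagonal pencil $\Lambda$ of size at most $C(\Omega,\rho)D^\kappa$ and a matrix $K$ with $\|K\|<1$ such that $p=\det(I-K\Lambda)$.
\item[(ii)] If $\Omega=\{z\colon\|\bP(z)\|<1\}$ with $\bP$ linear, then \eqref{eq:P} holds with all $n_r\le C(\bP,\rho)D^\kappa$.
\item[(iii)] There is $c=c(d)>0$ such that, for every $D$, some such $p$ has no representation $\det(I-\sum_jz_jA_j)$ of size less than $cD^\kappa$.
\end{enumerate}
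\end{thm}

\begin{proof}
(i) Let $r=\sqrt\rho$, let $C_0$ be as in Lemma \ref{lem:real}, and apply Lemma \ref{lem:factor} with $\varepsilon=\min\{1/4,1/(2C_0)\}$. Let $G$ be the $M\times M$ matrix with $v_1,\ldots,v_M$ on the diagonal, $v_0$ in position $(M,1)$, and zeros elsewhere. Let $J$ have ones on the superdiagonal and zeros elsewhere. Then
$$\det(I-J-G)=\prod_{i=1}^M(1-v_i)-v_0=p.$$
Write $v_i=c_i\Lambda_i(I-A_i\Lambda_i)^{-1}b_i$ by Lemma \ref{lem:real}. Taking direct sums gives $G=C\Lambda(I-A\Lambda)^{-1}B$, where $\Lambda$ has size $O(D^\kappa)$ and $A$ is strictly upper triangular. Put $K_0=A+B(I-J)^{-1}C$. Since $\det(I-A\Lambda)=\det(I-J)=1$, we have
$$\det(I-K_0\Lambda)=\det(I-(I-J)^{-1}G)=p.$$

Entrywise, $|K_0|\le\widehat K:=|A|+|B|(I-J)^{-1}|C|$. The same computation gives
$$\det(I-t\widehat K)=\prod_{i=1}^M(1-\hat v_i(t))-\hat v_0(t),\qquad\hat v_i(t)=t|c_i|(I-t|A_i|)^{-1}|b_i|.$$
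For $0\le t\le1$ we have $\hat v_i(t)\le1/2$ for $i\ge1$ and $\hat v_0(t)\le2^{-M-1}$, so this determinant is positive. By the Perron--Frobenius theorem, $\widehat K$ has spectral radius less than $1$. Hence the vectors $x=(I-\widehat K)^{-1}\mathbf1$ and $y=(I-\widehat K^\top)^{-1}\mathbf1$ are positive, and $\widehat Kx\le\theta x$, $\widehat K^\top y\le\theta y$ for some $\theta<1$. Put $S=\diag[\sqrt{y_i/x_i}\,]$. The Schur test with the vector $(\sqrt{x_iy_i})$ gives $\|S\widehat KS^{-1}\|\le\theta$. Since $S$ commutes with $\Lambda$, we may take $K=SK_0S^{-1}$.

(ii) By the Hahn--Banach theorem, a contractive form can be written as $\operatorname{tr}(T\bP(z))$ with $T$ of trace norm at most $1$. The singular value decomposition of $T$ turns this into $\alpha^*(\bP(z)\otimes I_s)\beta$, where $\alpha,\beta$ are vectors of norm at most $1$ and $s$ is the number of rows of $\bP$. So the pencil $\Lambda$ of (i), of size $N$ say, equals $X\bP_nY$, with contractions $X,Y$ and with all $n_r=sN$. Then $p=\det(I-YKX\bP_n)$.

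(iii) The polynomials of degree $D$ with $p(0)=1$ that are close to $1$ have no zeros in $\rho\Omega$. They form an open set of dimension $\binom{D+d}d-1\ge D^d/d!$. If all of them have representations of size at most $N$, then $dN^2\ge D^d/d!$ and $N\ge D$.
\end{proof}

\begin{cor}\label{cor:P}
Let $\bP=\bigoplus_r\bP^{(r)}$ be any matrix polynomial with $\bP(0)=0$. Regard it as a map into the space of $k$-tuples of matrices. Let $\B$ be the unit polyball of that space, and let $X$ be the Zariski closure of $\bP(\C^d)$. A polynomial $p$ has a representation \eqref{eq:P} if and only if $p=f\circ\bP$ for a polynomial $f$ that satisfies $f(0)=1$ and has a continuous logarithm on $X\cap\overline\B$.
\end{cor}

\begin{proof}
If \eqref{eq:P} holds, the same determinant defines a polynomial $f$ with no zeros on the convex set $\overline\B$, and $f$ has a logarithm there.

Conversely, the logarithm of $f$ extends to $X\cap\rho\B$ for some $\rho>1$, and it is holomorphic there. By Cartan's Theorem B, it extends further to a holomorphic function $h$ on $\rho\B$, and $e^h=f+\sum_jg_jf_j$, where the polynomials $f_j$ generate the ideal of $X$ and the $g_j$ are holomorphic. Replacing the $g_j$ by Taylor polynomials of high degree gives a polynomial that equals $f$ on $X$ and has no zeros on $\overline\B$. Apply Theorem \ref{thm:ball}(ii) to this polynomial on $\B$, and substitute $\bP$.
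\end{proof}

Our second main theorem allows zeros on the distinguished boundary.

\begin{thm}\label{thm:torus}
Let $p$ be a polynomial with $p(0)=1$ and no zeros in $\overline\D^d\setminus\T^d$. Then there are $n\in\mathbb Z_+^d$, a contraction $K$, and a polynomial $q$ such that
$$pq=\det(I-KZ_n).$$
\end{thm}

\begin{proof}
Taking direct sums, we may assume that $p$ is irreducible. Suppose that the conclusion fails, and take the local state of Lemma \ref{lem:state}. Computing $L(s_js_k)$ in two ways gives $\chi(s_j)L(s_k)=\chi(s_k)L(s_j)$. So there is a real number $\gamma$ with
$$|\chi(b_j)|^2-|\chi(a_j)|^2=\chi(s_j)=\gamma L(s_j),\qquad j=1,\ldots,d.$$

If $\gamma>0$, then the $b_j$ are units of $\cO$, and $(\chi(z_1),\ldots,\chi(z_d))$ is a zero of $p$ in $\overline\D^d\setminus\T^d$. This is excluded.

If $\gamma<0$, then the $a_j$ are units, and the point with coordinates $\chi(b_j/a_j)$ lies in $\overline\D^d\setminus\T^d$. Let $\bar p$ be $p$ with conjugated coefficients. Then $u=\bar p(b_1/a_1,\ldots,b_d/a_d)$ is a unit of $\cO$. In the ring $\cR/(s_1,\ldots,s_d)$ we have $b_j\bar b_j=a_j\bar a_j$, so $\bar b_j$ is invertible and $\bar a_j/\bar b_j=b_j/a_j$. The conjugate of the relation $p(z)=0$ shows that $u=0$ in this ring. Hence $1\in(s_1,\ldots,s_d)\subset\cM$, and $L(s_j)=\chi(s_j)L(1)\le0$ for all $j$. This is also excluded.

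Thus $\gamma=0$. All the $a_j$ and $b_j$ are units, and $\zeta_j=\chi(z_j)\in\T$. Put $x_j=i(\zeta_j-z_j)/(\zeta_j+z_j)\in\cO$. Then $\chi(x_j)=0$ and
$$\Delta x_j=\frac{s_j}{|b_j(\zeta_j+z_j)|^2}\in\cM,$$
so the numbers $\omega_j=L(\Delta x_j)$ are nonnegative and not all zero. The polynomial
$$Q(w)=p\Big(\zeta_1\frac{i-w_1}{i+w_1},\ldots,\zeta_d\frac{i-w_d}{i+w_d}\Big)\prod_{j=1}^d(i+w_j)^{\deg p}$$
satisfies $Q(x)=0$ in $F$. If $u\in\R^d$ and $\im\lambda>0$, then $w=u+\lambda\omega$ corresponds to a point of $\overline\D^d\setminus\T^d$, so $Q(w)\ne0$. This contradicts Proposition \ref{prop:local}.
\end{proof}

A real form $h$ on $\R^\nu$ is hyperbolic with respect to $e$ if $h(e)\ne0$ and $h(x-te)$ has only real roots $t$ for every real $x$. Let $\Gamma$ be the component of $e$ in $\{h\ne0\}$. By G\aa rding's theorem \cite{Garding}, $\Gamma$ is an open convex cone, and $h(x+iy)\ne0$ for $x\in\Gamma$ and $y\in\R^\nu$.

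\begin{cor}\label{cor:hyp}
For every hyperbolic form $h$ and every compact subset of $\Gamma$, there is a Hermitian pencil $H(x)=\sum_jx_jH_j$ such that $H$ is positive definite on that subset and $h$ divides $\det H$.
\end{cor}

\begin{proof}
We use twice the following consequence of the Schur complement formula. Suppose that $\ker T=\ker T^*$, and that the compression of a homogeneous linear pencil $A(w)$ to this subspace has nonzero determinant. Then that determinant is, up to a nonzero constant, the lowest homogeneous part of $\det(T+A(w))$.

Choose $e_1,\ldots,e_d\in\Gamma$ so that the compact set lies in the interior of the cone they generate, and put $Ew=\sum_jw_je_j$. The map $E$ is onto. By G\aa rding's theorem, the only zero in $\overline\D^d$ of
\begin{equation}\label{eq:hp}
p(z)=h(E(\mathbf1-z))/h(E\mathbf1)
\end{equation}
is $\mathbf1=(1,\ldots,1)$. Take $K$ from Theorem \ref{thm:torus}. With $z=\mathbf1-w$, the form $h\circ E$ divides $\det(I-K+KW_n)$, where $W_n=\bigoplus_jw_jI_{n_j}$. As $K$ is a contraction, $\ker(I-K)=\ker(I-K^*)$. The compression of $KW_n$ to this subspace equals that of $W_n$. It is therefore a pencil $A(w)=\sum_jw_jA_j$ with $A_j\ge0$ and $\sum_jA_j=I$. Taking lowest homogeneous parts shows that $h\circ E$ divides $\det A$.

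Choose a real $\xi\in\ker E$ for which the rank of $A(\xi)$ is maximal, and let $B(w)$ be the compression of $A(w)$ to $\ker A(\xi)$. If $B(\tau)\ne0$ for some real $\tau\in\ker E$, then $A(\xi+\varepsilon\tau)$ has larger rank for small $\varepsilon\neq0$. So $B$ vanishes on $\ker E$, and $B=H\circ E$ for a Hermitian pencil $H$. Since $h(Ew)=h(E(\xi+w))$ divides $\det(A(\xi)+A(w))$, it divides $\det B(w)$. Thus $h$ divides $\det H$. Finally, $H(e_j)\ge0$ and $\sum_jH(e_j)=I$, so $H$ is positive definite in the interior of the cone generated by the $e_j$.
\end{proof}

We end by showing that Theorem \ref{thm:torus} needs both the factor $q$ and the polydisk. Part (i) rests on a classical parameter count; for finer obstructions, see \cite{Branden}. Part (ii) is taken from \cite{KPS}, where it is proved for the Euclidean ball.

\begin{prop}\label{prop:sharp}
\begin{enumerate}
\item[(i)] For $d\ge4$, there is a polynomial $p$ with $p(0)=1$, whose only zero in $\overline\D^d$ is $\mathbf1$, and which has no representation \eqref{eq:polydisk}.
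\item[(ii)] On every matrix polyball other than a polydisk, some stable polynomial divides no polynomial $\det(I-K\bP_n)$ with $\|K\|\le1$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $D$ be even. The form $\prod_{j=1}^{D/2}(x_1^2-j(x_2^2+\cdots+x_d^2))$ has simple real roots in $x_1$ for every real $(x_2,\ldots,x_d)\ne0$. Fix a basis $e_1,\ldots,e_d$ in its cone. All nearby real forms $h$ of degree $D$ are hyperbolic, and their cones contain this basis. If the polynomial \eqref{eq:hp} has a representation \eqref{eq:polydisk}, the preceding proof gives $h\circ E=c\det A$, with $c$ real and $A$ a Hermitian pencil of size $D$. Such forms depend on at most $dD^2+1$ real parameters. For $d\ge4$ and large $D$, this is less than the dimension $\binom{D+d-1}{d-1}$ of the space of forms.

(ii) One of the matrix variables has two entries $z_1,z_2$ in a common row or column, and $1-z_1^2-z_2^2$ is stable. Suppose that it divides $\det(I-K\bP_n)$ with $\|K\|\le1$, and set the other variables equal to zero. After a transposition if necessary, it divides $\det(I-z_1K_1-z_2K_2)$, where $K_1^*K_1+K_2^*K_2\le I$. So for each $\theta$ there is $v\ne0$ with $v=\cos\theta\,K_1v+\sin\theta\,K_2v$. Equality in the Cauchy--Schwarz inequality gives $K_1v=\cos\theta\,v$. Then $K_1$ has infinitely many eigenvalues, which is absurd.
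\end{proof}

Part (i) also shows that, on $\D^d$ with $d\ge4$, the constant in Theorem \ref{thm:ball}(ii) cannot be independent of $\rho$. Otherwise the polynomials $p(z/\rho)$ would have representations of bounded size, and a limit as $\rho\to1$ would represent $p$.

\end{document}
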